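\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\nc}{\newcommand}
\nc{\bC}{\mathbb C}\nc{\bR}{\mathbb R}\nc{\bZ}{\mathbb Z}
\nc{\cA}{\mathcal A}\nc{\cN}{\mathcal N}\nc{\cO}{\mathcal O}
\nc{\cP}{\mathcal P}\nc{\cW}{\mathcal W}
\nc{\g}{\mathfrak g}\nc{\tg}{\widetilde{\mathfrak g}}
\nc{\fp}{\mathfrak p}\nc{\fq}{\mathfrak q}\nc{\fn}{\mathfrak n}
\nc{\la}{\lambda}\nc{\al}{\alpha}\nc{\om}{\omega}\nc{\ga}{\gamma}
\nc{\ve}{\varepsilon}\nc{\ol}{\overline}
\nc{\Gr}{\mathrm{Gr}}\nc{\sW}{\mathsf W}\nc{\hW}{\widehat{\mathsf W}}
\nc{\Dsg}{D_{\mathrm{sg}}}
\nc{\Hom}{\operatorname{Hom}}\nc{\End}{\operatorname{End}}
\nc{\Ext}{\operatorname{Ext}}\nc{\Ind}{\operatorname{Ind}}
\nc{\St}{\operatorname{St}}\nc{\gr}{\operatorname{gr}}

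\title[Noncommutative crepant resolutions in all types]{Noncommutative crepant resolutions of affine Schubert varieties in all types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which transversal slices in the affine Grassmannian of a simple group have a noncommutative crepant resolution. An affine Schubert variety has one near every point exactly when its coweight is a sum of restrictions of minuscule weights of the simply-laced Lie algebra unfolding the dual group. In simply-laced types, this happens only when a symplectic resolution exists. In the other types there are many more cases, including every affine Schubert variety of type B and infinite families in types $F_4$ and $G_2$. The resolutions are explicit, and their construction uses neither a commutative resolution nor positive characteristic.
\end{abstract}

\maketitle
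\tableofcontents

\section{Introduction}

\subsection{Resolutions from tilting bundles}
Let $R$ be a normal Gorenstein domain. A \emph{noncommutative crepant resolution} (NCCR) of $R$ is an algebra $\End_R(M)$, with $M\neq0$ finitely generated and reflexive, which is a Cohen--Macaulay $R$-module and has finite global dimension \cite{VdB}. The noncommutative Springer resolution is an example. It is the source of the exotic t-structures, and of the canonical bases in K-theory, studied in \cite{BM}.

Dumanski and Krylov \cite{DK} constructed such resolutions for the affine Schubert varieties $\ol\Gr^\la$ of $\mathrm{GL}_n$, and described the resulting bases. They raised the problem of constructing noncommutative resolutions for other groups, and made a conjecture for $\la$ a sum of minuscule coweights. That restriction comes from the method. The constructions of \cite{BM,Kal08,Web1,DK} all rely on a tilting bundle on a symplectic resolution, and for the other $\la$ the deepest transversal slice has no symplectic resolution \cite[Theorem~2.9]{KWWY}. For example, they give nothing for $F_4$, $G_2$ and $E_8$.

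In this paper we decide the existence of an NCCR for every group and every $\la$.

\subsection{The main results}
\subsubsection{The classification}
Let $G$ be a simple adjoint group over $\bC$. Write the Langlands dual Lie algebra as $\g^\vee=\tg^\sigma$. Here $\tg$ is simply-laced, and $\sigma$ is an automorphism of its Dynkin diagram with no edge inside an orbit; $\sigma=1$ if $G$ is simply-laced. We denote by $\om_p,\al_p$ the fundamental weights and simple roots of $\tg$. A weight $\ga$ of $\tg$ restricts to a coweight $\bar\ga$ of $G$. The nodes $i$ of $G$ are the $\sigma$-orbits. For $p\in i$, the restrictions of $\om_p$ and $\al_p$ are the fundamental coweight $\om_i$ and the simple coroot $\al_i$.

We call a pair $(p,\ga)$ \emph{singular} if $\om_p-\ga$ is a weight of the irreducible $\tg$-module $V(\om_p)$ which is not in the Weyl group orbit of $\om_p$. For dominant coweights $\mu\le\la$, let $\cW^\la_\mu$ be the transversal slice to $\Gr^\mu$ in $\ol\Gr^\la$ at $t^\mu$.

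\begin{thm}\label{thm:main}
Let $\la=\om_{i_1}+\dots+\om_{i_m}$. The following are equivalent.
\begin{enumerate}
\item[(a)] The ring $\bC[\cW^\la_\mu]$ has an NCCR.
\item[(b)] For all dominant $\nu$ with $\mu\le\nu\le\la$, the complete local ring of $\ol\Gr^\la$ at $t^\nu$ has an NCCR.
\item[(c)] There is no singular pair $(p,\ga)$ with $p\in i_1\cup\dots\cup i_m$ and $\bar\ga\le\la-\mu$.
\end{enumerate}
\end{thm}

For simply-laced $G$, condition (c) is the criterion of \cite{KWWY} for a symplectic resolution. So in these types an NCCR exists if and only if a symplectic resolution does. In the other types the two conditions differ. Call $\om_i$ \emph{admissible} if it is the restriction of a minuscule weight of $\tg$.

\begin{cor}\label{cor:table}
The variety $\ol\Gr^\la$ has an NCCR near every point if and only if $\la$ is a sum of admissible coweights. In simply-laced types these are the minuscule coweights. In the other types they are as follows, where $\theta$ is the highest root of $G$.
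\[
\begin{array}{c|c|c|c}
G&\tg&\text{admissible}&\text{minuscule}\\ \hline
B_r&A_{2r-1}&\om_1,\dots,\om_r&\om_1\\
C_r&D_{r+1}&\om_1,\ \om_r&\om_r\\
F_4&E_6&\theta^\vee&\text{none}\\
G_2&D_4&\theta^\vee&\text{none}
\end{array}
\]
\end{cor}

The slice $\cW^{\theta^\vee}_0$ is the closure of the minimal nilpotent orbit \cite{MOV}. Hence:

\begin{cor}\label{cor:min}
The closure of the minimal nilpotent orbit of a simple Lie algebra has an NCCR if and only if the type is not D or E.
\end{cor}

Type A of this corollary is studied in \cite{Har}, and in type C the singularity is $\bC^{2r}/\pm1$. In types B, $G_2$ and $F_4$, the closest earlier results are the Lefschetz exceptional collections on adjoint varieties of Kuznetsov and Smirnov (see \cite{Kuz,Smi}), which give categorical resolutions of the cones.

\subsubsection{Gluing}
For $\la$ as in Corollary~\ref{cor:table}, we show that our local resolutions are Morita equivalent on overlaps. They glue to a $G(\cO)\rtimes\mathbb G_m$-invariant stack of abelian categories on $\ol\Gr^\la$ (Proposition~\ref{prop:glue}).

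\subsection{Outline of arguments}
\subsubsection{Existence}
Nakajima and Weekes \cite{NW} realized $\cW^\la_\mu$ as a Coulomb branch with symmetrizers. From the periodic hyperplane arrangement of this theory we build an algebra $A$, with a deformation $A_\hbar$. It is a version with symmetrizers of Webster's algebra \cite{Web1,Web2}, defined here by divisibility conditions in the spirit of \cite{GKV}.

Each face of the arrangement gives a subalgebra, which is a product of Khovanov--Lauda--Rouquier--Webster (KLRW) algebras for $\tg$. The appearance of $\tg$ in the representation theory of quantized slices was found in \cite{NW} and developed in \cite{VV}. We resolve every $A$-module by modules induced from these subalgebras, adapting the resolution of Opdam and Solleveld \cite{OS} for affine Hecke algebras. This shows that $A$ is always Cohen--Macaulay, and that it has finite global dimension when (c) holds.

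\subsubsection{Non-existence}
If (c) fails, we pass to a minimal bad slice. There the quantization $A_1$ is a simple ring, and its singularity category embeds into stable categories of zigzag algebras of type D or E. An arbitrary NCCR would deform to an $A_1$-module without self-extensions in a long range of degrees. These stable categories have no such object, so the module is projective, and this gives a contradiction. The fact about zigzag algebras is close to the classification in \cite{DaK}; we prove what we need directly.

\subsection{Directions for future research}
Two questions are not settled here. First, we do not show that the stack of Proposition~\ref{prop:glue} comes from a single equivariant sheaf of algebras, as \cite[Conjecture~4.1]{DK} predicts for sums of minuscule coweights. Second, we do not describe the basis of simple modules. We expect it to be a canonical basis in the $\mu$-weight space, for $\g^\vee$, of $\bigotimes_kV(\om_{p_k})$, where $p_k\in i_k$.

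\subsection{The paper is organized as follows}
Section~\ref{sec:alg} defines $A$ and relates it to the slice. Section~\ref{sec:loc} studies the local subalgebras. Sections~\ref{sec:ex} and~\ref{sec:non} prove existence and non-existence, respectively.

\section{An order attached to a periodic arrangement}\label{sec:alg}

We use the following facts from \cite{KWWY}. The slice $Y=\cW^\la_\mu$ has symplectic singularities, so it is normal and Gorenstein. Its symplectic leaves are its intersections with the orbits $\Gr^\nu$, $\mu\le\nu\le\la$. The product of $Y$ with an affine space is an open neighborhood of $t^\mu$ in $\ol\Gr^\la$. By \cite{Kal06}, the leaves are the components of the strata defined by iterated singular loci. So they are preserved by every connected group of automorphisms.

\subsection{The arrangement}
Write $\la-\mu=\sum v_i\al_i$ and $n=\sum v_i$. Then $\dim Y=2n$, and we assume $n>0$. Let $d_i=|i|$ and $d_{ij}=\min(d_i,d_j)$. Normalize the invariant form by $(\al_i,\al_i)=2/d_i$. Then $(\om_i,\al_i)=1/d_i$, and $(\al_i,\al_j)=-1/d_{ij}$ for adjacent $i,j$.

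Give the indices $a=1,\dots,n$ colours $i(a)$, using the colour $i$ exactly $v_i$ times. Orient the Dynkin diagram of $G$, and fix $s_1,\dots,s_m\in\bR$ distinct modulo $\bZ$. Consider the following affine functions on $\bR^n$:
\begin{align*}
&x_a-x_b-l, && a\ne b,\ i(a)=i(b),\ l\in d_{i(a)}\bZ &&\text{(\emph{roots})};\\
&x_a-x_b-l, && i(b)\to i(a),\ l\in d_{i(a)i(b)}\bZ &&\text{(\emph{matter})};\\
&x_a-s_k-l, && i(a)=i_k,\ l\in d_{i(a)}\bZ &&\text{(\emph{matter})}.
\end{align*}
Their zero sets are the \emph{walls}. Let $\sW=\prod S_{v_i}$, $\Lambda=\bigoplus_a d_{i(a)}\bZ$ and $\hW=\sW\ltimes\Lambda$. We write $t^\xi$ for the translation by $\xi\in\Lambda$. The group $\hW$ preserves both sets of functions.

If $\beta$ is the part of $\la-\mu$ on a connected component of its support, then $(\la,\beta)=(\mu,\beta)+(\beta,\beta)>0$. So each component contains some $i_k$. It follows that the linear parts of the matter functions span, and all faces of the arrangement are bounded. There are finitely many faces modulo $\hW$. The stabilizer $\sW_F$ of a face $F$ is generated by the reflections in the root walls through $F$, and it fixes $F$ pointwise.

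Let $\St(F)$ be the set of chambers whose closure contains $F$. For a chamber $C$, the \emph{gate} $F\circ C\in\St(F)$ is the chamber lying on the same side as $C$ of every wall through $F$. A gallery is \emph{minimal} if it crosses no wall twice. Every $D\in\St(F)$ is joined to $C$ by a minimal gallery through the gate. Let $\ell(C',C)$ be the number of root walls separating $C$ and $C'$.

\subsection{The algebra}
Let $S=\bC[y_1,\dots,y_n,\hbar]$. To $f=\sum c_ax_a+c$ attach $\hat f=\sum c_ay_a+c\hbar$. This defines an action of $\hW$ on $S$. Everything in this subsection also holds with $\hbar$ replaced by $0$ or $1$.

Let $S'$ be the localization of $S$ at the elements $\hat\al$, for all roots $\al$. The affine nil-Hecke algebra $\cN\subset S'\rtimes\hW$ is generated by $S$, $\hW$ and the operators $\partial_\al=\hat\al^{-1}(1-s_\al)$. Let $\phi(C',C)$ be the product of $\hat f$ over the matter functions with $f|_C<0<f|_{C'}$. Let $\rho(C',C)$ be the same product over the roots.

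Define a category $\cA$ whose objects are the chambers, with
\[
\Hom(C,C')=\Big\{\sum_{w\in\hW} f_ww\in\cN\ \Big|\ f_w\in\phi(C',wC)S'\text{ for all }w\Big\}.
\]
The product of $\cN$ defines a composition, because $\phi(C'',C)$ divides $\phi(C'',C')\phi(C',C)$. Each $w$ is an isomorphism $C\to wC$.

For adjacent chambers, put $r(C',C)=\phi(C',C)$ across a matter wall. Across a root wall put $r(C',C)=\partial_\al$, where $\al|_{C'}>0$. In general, $r(C',C)\in\Hom(C,C')$ denotes the product of these elements along some minimal gallery.

\begin{lem}\label{lem:basis}
We have
\begin{equation}\label{eq:tri}
r(C',C)=\frac{\phi(C',C)}{\rho(C',C)}+\sum_{\ell(C',uC)<\ell(C',C)}f_uu .
\end{equation}
For any choice of minimal galleries, the elements $r(C',wC)w$, $w\in\hW$, form a left and a right $S$-basis of $\Hom(C,C')$.
\end{lem}
\begin{proof}
Expand the product. Each choice of a term $s_\al$ folds the gallery and removes one crossing of a root wall. This gives \eqref{eq:tri}, and hence linear independence.

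If the matter factors are omitted, these elements become, up to signs, a Kostant--Kumar basis of $\cN$ \cite{KoK}. So let $\sum f_ww\in\Hom(C,C')$, and let $w$ maximize $\ell(C',wC)$ on its support. Then $f_w\in\rho(C',wC)^{-1}S$. Matter forms are coprime to root forms, so the numerator of $f_w$ is divisible by $\phi(C',wC)$. Subtract a left or right multiple of $r(C',wC)w$, and induct.
\end{proof}

Let $A_\hbar$ be the endomorphism algebra of the sum of representatives of the $\hW$-orbits of chambers. We identify $A_\hbar$-modules with linear functors on $\cA$. By the lemma, $A_\hbar$ is free over $\bC[\hbar]$, and its specializations $A=A_0$ and $A_1$ are given by the same definition.

The matter functions fall into finitely many families $\chi+c+d_\chi\bZ$, with $\chi$ linear. Put $\deg y_a=\deg\hbar=2$, $\deg\sW=0$ and $\deg t^\xi=\sum_\chi\chi(\xi)/d_\chi$. For $w\in t^\xi\sW$, counting walls shows that the degree of $r(C',wC)w$ is, up to a bounded error,
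\[
\int_0^\infty\sum_\pm\big((\mu,\beta^\pm_u)+(\beta^\pm_u,\beta^\pm_u)\big)\,du,
\qquad \beta_u^\pm=\sum_{\pm\xi_a>u}\al_{i(a)}.
\]
This is at least a positive multiple of $\max|\xi_a|$. So the grading of $A_\hbar$ is bounded below and has finite-dimensional components.

\subsection{Relation to the slice}
In this subsection $\hbar=0$. The polynomial $\phi_\xi=\phi(C,C+\xi)$ is then independent of $C$. The center $Z(\cN)$ lies in $\bC(y)[\Lambda]^{\sW}$. Put
\[
R=\Big\{\sum f_\xi t^\xi\in Z(\cN)\ \Big|\ f_\xi\in\phi_\xi S'\Big\}.
\]
This is a graded central subalgebra of $A$. It contains $S^\sW$.

We recall what we need from \cite{NW}. The Coulomb branch ring for these data is isomorphic to $\bC[Y]$ \cite[\S4]{NW}. It is free over $S^\sW$. It is a subring of the equivariant homology ring of the affine Grassmannian of $\prod\mathrm{GL}_{v_i}$, which is $Z(\cN)$. By the localization theorem (\cite[\S5]{BFN}, \cite[\S2]{NW}), it agrees with $Z(\cN)$ off the hyperplanes $\chi=0$. At a generic point of such a hyperplane, it agrees with the ring of the abelian theory, which has the basis $\phi_\xi t^\xi$.

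A free module is the intersection of its localizations in height one. Therefore $R=\bC[Y]$. This domain is positively graded, since its grading is bounded below with finite-dimensional components. The leaf $\{t^\mu\}$ is fixed by the grading action, so it is the vertex.

Choose a chamber $C_0$ whose closure contains a $\sW$-fixed point on no matter wall. Then $\End(C_0)$ contains the finite nil-Hecke algebra of $\sW$. This is a matrix algebra in which the symmetrizer $e$ is a full idempotent. So $\mathrm{id}_{C_0}\in AeA$ and $e\cN e=Z(\cN)e$. The divisibility conditions give $eAe=Re$. Put $M=Ae$.

\begin{prop}\label{prop:order}
The algebra $A$ is a finite $R$-module. The map $A\to\End_R(M)$ is an isomorphism at all primes of height at most one.
\end{prop}
\begin{proof}
After inverting the nonzero elements of $S^\sW$, the algebra $A$ becomes a matrix algebra over $\bC(y)[\Lambda]\rtimes\sW$. By Galois theory, it becomes a matrix algebra over $\operatorname{Frac}R$ after further localization, and $e$ has rank one there. Hence $M$ embeds into the $R$-dual of a finitely generated submodule of $eA$ of full rank. So $M$ is finite over $R$, and so is $A\subset\End_R(M)$.

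Let $\fp\subset R$ have height one. It suffices to show that $\mathrm{id}_C\in(AeA)_\fp$ for all $C$. By flatness, $\fp\cap S^\sW$ has height at most one. So $\fp$ misses either the product of all $\chi$, or the discriminant $\Delta$. In the first case all chambers are isomorphic over $R_\fp$, and we are done.

Otherwise let $R'=\bigoplus_\xi S[\Delta^{-1}]\phi_\xi t^\xi$. It lies in $\End(C)[\Delta^{-1}]$, and $R'^{\sW}=R[\Delta^{-1}]$. A prime $\fq\subset R'$ over $\fp$ contains exactly one of the linear forms $\chi$. There is $\xi$ with $\chi(\xi)\ne0$ and $\phi_\xi t^\xi\notin\fq$, since otherwise $\dim R'/\fq\le2n-2$. Consider the following morphism $C\to C_0\to C$:
\[
\phi(C,C_0+N\xi)\,t^{N\xi}\cdot\phi(C_0,C+N\xi)\,t^{N\xi}.
\]
For large $N$, no wall parallel to $\chi$ is crossed twice on the way from $C+2N\xi$ through $C_0+N\xi$ to $C$. So this morphism is $(\phi_\xi t^\xi)^{2N}$ times a product of other matter forms, and it is not in $\fq$. This holds for every $\fq$ over $\fp$. Hence the ideal $R'_\fp\cap(AeA)_\fp$ is the unit ideal.
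\end{proof}

\section{Local algebras}\label{sec:loc}

For a ring $B$, let $\Dsg(B)$ be the bounded derived category of \emph{all} $B$-modules, modulo bounded complexes of projectives. The algebras in this section are graded and finite over a positively graded central subring. Such an algebra has finite global dimension if and only if its graded simple modules have finite projective dimension. This property is preserved by tensor products.

\subsection{Unfolding}
Let $H_\ga$ be the KLR algebra of $\tg$ of weight $\ga$ \cite{KL}. It has finite global dimension \cite{Kat,McN}. Add to the diagram of $\tg$ a node $\infty$, joined to $p$. Let $H^p_\ga$ be the KLR algebra of weight $\ga+\al_\infty$, modulo the dot on the strand $\infty$, which is central. This is a KLRW algebra with one red strand \cite{Web17}.

Let $\cA_F\subset\cA$ be the subcategory with objects $\St(F)$ and morphisms supported on $\sW_F$. Its morphism spaces have the bases $r(C',wC)w$, $w\in\sW_F$.

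Choose $p_i\in i$ so that $p_i,p_j$ are adjacent whenever $i,j$ are. Choose a representative $u_c$ of each class $c\in\bR/\bZ$, taking $u_c=s_k$ if $s_k\in c$. Fix $x\in F$. If $x_a\in c$, give $a$ the label $\sigma^{x_a-u_c}p_{i(a)}$. Let $\ga_c$ be the sum of the simple roots of $\tg$ labelling these indices. Then $\sum_c\bar\ga_c=\la-\mu$.

\begin{lem}\label{lem:unfold}
For $\hbar=0$ or $1$, the category $\cA_F$ is Morita equivalent to the tensor product over $c$ of the following algebras: $H^{p_{i_k}}_{\ga_c}$ if $s_k\in c$, and $H_{\ga_c}$ if $c$ contains no $s_k$. The dots correspond to $y_a-x_a\hbar$.
\end{lem}
\begin{proof}
The root walls through $x$ correspond to pairs of indices in the same class with equal labels. The matter walls through $x$ correspond to pairs in the same class with adjacent labels, and to indices in the class of $s_k$ with label $p_{i_k}$.

Order the indices in each class, together with $\infty$ in the class of $s_k$. This determines a chamber of $\St(F)$, and all of them arise. In the variables $y_a-x_a\hbar$, the elements $r(C',C)$ for adjacent chambers are, up to sign, the crossings in the faithful polynomial representation of the KLR algebra \cite{KL}. Faithfulness persists when the dot on $\infty$ is zero, by triangularity. Both algebras are generated by dots and crossings.
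\end{proof}

\subsection{Reduction to the cyclotomic quotient}
Let $\ve\in H^p_\ga$ be the sum of the idempotents of the words not beginning with $\infty$. The quotient $T^p_\ga=H^p_\ga/(\ve)$ is the cyclotomic KLR algebra for $V(\om_p)$. It is finite-dimensional and symmetric \cite{SVV,Web17}. By \cite{KK}, its graded projective modules categorify the weight space $\om_p-\ga$, and their graded $\Hom$ pairing is the Shapovalov form. An extremal vector is a monomial in divided powers of norm one. So $T^p_\ga$ is semisimple (possibly zero) if $(p,\ga)$ is not singular.

\begin{lem}\label{lem:KLRW}
Suppose that no pair $(p,\ga')$ with $\ga'<\ga$ is singular. Put $H=H^p_\ga$ and $T=T^p_\ga$. Then $T\otimes^L_H-$ induces an equivalence $\Dsg(H)\simeq\Dsg(T)$. The modules $X$ with $T\otimes^L_HX=0$ have uniformly bounded projective dimension. If $(p,\ga)$ is not singular, then $H$ has finite global dimension.
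\end{lem}
\begin{proof}
Write $\circ$ for the induction product. It is exact and preserves projectives.

\emph{Step 1. For every $\ga$, the module $T^p_\ga$ has a finite projective resolution over $H^p_\ga$ whose higher terms lie in $\operatorname{add}(H^p_\ga\ve)$.} This is a form of the exact sequence of \cite{KK}. Let $q$ be a node and $X=T^p_{\ga-\al_q}$. All words of $X$ begin with $\infty$. So the Mackey formula gives a map $H_{\al_q}\circ X\to X\circ H_{\al_q}$ which is bijective after applying $\ve$. Its cokernel is the summand of $T^p_\ga$ given by the words ending in $q$.

Its kernel is a finitely generated graded $T^p_\ga$-module, so the sum of all dots acts on it nilpotently. That sum acts injectively on $H_{\al_q}\circ X$. So the kernel is zero. Step 1 follows by induction on $\ga$, by taking cones.

\emph{Step 2. The algebra $\ve H\ve$ has finite global dimension.} Let $L$ be a graded simple $H$-module with $\ve L\neq0$. Let $k>0$ be the largest number of letters preceding $\infty$ in a word of $L$. Then $L$ is a quotient of $L'\circ L''$, where $L'$ is a simple $H_\beta$-module, $\beta$ has height $k$, and $L''$ is a simple $T^p_{\ga-\beta}$-module. By the shuffle formula, the other composition factors of $L'\circ L''$ have smaller $k$.

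The algebra $T^p_{\ga-\beta}$ is semisimple. So by Step 1, $L'\circ L''$ has a finite resolution by modules in $\operatorname{add}(H\ve)$. By induction on $k$, the module $\ve L$ has finite projective dimension over $\ve H\ve$.

\emph{Step 3.} Step 1 gives $T\otimes_H^LT=T$. Hence there is a triangle
\[
H\ve\otimes^L_{\ve H\ve}\ve X\to X\to T\otimes^L_HX .
\]
By Step 2, for a module $X$ the first term is a complex of projectives of uniformly bounded length. By Step 1 and the anti-involution of $H$, the module $T$ has finite projective dimension on both sides. All the claims follow.
\end{proof}

\subsection{Minimal singular pairs}
Call a singular pair \emph{minimal} if it satisfies the hypothesis of Lemma~\ref{lem:KLRW}.

\begin{lem}\label{lem:zigzag}
Let $(p,\ga)$ be a minimal singular pair, and let $n$ be the height of $\ga$. Then $\om_p-\ga$ is dominant, and $\ga$ is the highest root of a subdiagram $J\ni p$ of type D or E. In particular $n\ge5$. The algebra $T=T^p_\ga$ is not semisimple and has finite representation type. Each non-projective indecomposable $T$-module $X$ has $\Ext^i_T(X,X)\neq0$ for some $0<i<2n-1$.
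\end{lem}
\begin{proof}
By minimality, $\om_p-\ga$ is dominant, and there is no dominant weight strictly between it and $\om_p$. By \cite[Theorem~2.8]{Ste}, $\ga$ is then the highest root of its support $J$, and either $|J|=1$ or $\om_p-\ga$ vanishes on $J$. The first case is impossible, since $\om_p$ is fundamental. So $\om_p$ restricts to the highest root of $J$, and $J$ has type D or E.

Thus $T$ categorifies the zero weight space of the adjoint representation for $J$. Its graded Cartan matrix is $(1+q^2)+q\mathsf a$, where $\mathsf a$ is the adjacency matrix of $J$. Since $T$ is symmetric, the projective cover $P_j$ of the simple module $L_j$ has the layers $L_j$, $\bigoplus_{j'\sim j}L_{j'}$, $L_j$. These are the layers of the zigzag algebra of \cite{HK}.

A non-simple, non-projective indecomposable module has socle equal to its radical. Suppose it has top $b_1$ and socle $b_0$, as dimension vectors. Then its syzygy is simple, or has top $\mathsf ab_1-b_0$ and socle $b_1$. The Perron eigenvalue of $\mathsf a$ is $2\cos(\pi/h)$, where $h=n+1$. Pairing with the Perron vector, we see that this recursion cannot stay positive for more than $h$ steps. So some syzygy $\Omega^kX$ with $k\le h$ is simple. Hence $T$ has finite type, and we may assume $X=L_j$.

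Take a shortest path $j=j_0,\dots,j_l$ such that $j_l$ has at least two neighbors off the path. Then $\Omega^{l+1}L_j$ has socle $L_{j_l}$, and its top is the sum of the simple modules at these neighbors. The module $\Omega^{-l-1}L_j$ has the same two layers in the opposite order. So
\[
\dim\Hom(\Omega^{l+1}L_j,\Omega^{-l-1}L_j)\ge2 .
\]
A map which factors through a projective module factors through the injective hull $P_{j_l}$ of the source. Such maps span at most a line. Hence $\Ext^{2l+2}_T(L_j,L_j)\ne0$. Finally, $2l+2\le2|J|-4<2n-1$.
\end{proof}

\section{Construction of the resolution}\label{sec:ex}

\subsection{The cellular resolution}
Let $\hbar=0$ or $1$, and put $\Ind_F=\cA\otimes_{\cA_F}-$. In Lemma~\ref{lem:basis}, choose galleries through the gates. For $D\in\St(F)$ this gives
\begin{equation}\label{eq:gate}
\Hom(D,C)=\bigoplus_{u\in\hW/\sW_F}r(C,uF\circ C)\,u\cdot\Hom_{\cA_F}\big(D,u^{-1}(uF\circ C)\big).
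\end{equation}
There is a similar decomposition on the other side. So $\Ind_F$ and restriction to $\cA_F$ are both exact and preserve projectives.

Let $X$ be an $\cA$-module. Conjugation by $w$ identifies $\Ind_FX$ with $\Ind_{wF}X$. If $F''$ lies in the closure of $F$, then $\cA_F\subset\cA_{F''}$, and there is a map $\Ind_FX\to\Ind_{F''}X$. Orient the faces $\hW$-invariantly. With the cellular incidence signs we obtain a complex
\[
K_j(X)=\bigoplus_{F\bmod\hW,\ \dim F=j}\Ind_FX,\qquad 0\le j\le n .
\]

\begin{prop}\label{prop:cell}
The complex $K_\bullet(X)$ is a resolution of $X$.
\end{prop}
\begin{proof}
Fix a chamber $C$. Define the \emph{size} $|D|$ of a chamber to be the pair consisting of $\ell(C,D)$ and the total number of walls separating $C$ from $D$. Sizes are well-ordered lexicographically. By \eqref{eq:gate},
\[
K_j(X)(C)=\bigoplus_{\dim F=j}r(C,F\circ C)\otimes X(F\circ C),
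\]
where the sum is over all faces. Filter this by the size of $F\circ C$.

Let $F''$ be a facet of $F$, and put $D=F\circ C$ and $D''=F''\circ C$. By \eqref{eq:tri}, the element $r(C,D)$ equals $r(C,D'')r(D'',D)$ plus terms with smaller $\ell$. Also, either $D''=D$ or $|D''|<|D|$. So the differential preserves the filtration. The associated graded complex is the sum over $D$ of $X(D)$ tensored with the cellular chains on the faces $F$ with $F\circ C=D$.

These are the faces of the polytope $\ol D$ which lie in no facet visible from a point of $C$. For $D\ne C$, the union of the visible facets is contractible, so this relative chain complex is acyclic. For $D=C$ its homology is $\bC$, in degree zero, and the augmentation identifies the contribution with $X(C)$.
\end{proof}

\subsection{The Cohen--Macaulay property}
Let $\hbar=0$.

\begin{lem}\label{lem:frob}
Let $D_0,D_1\in\St(F)$ be separated by all the walls through $F$. Let $\tau\colon\Hom_{\cA_F}(D_0,D_1)\to S$ be the coefficient of $r(D_1,D_0)$. For every $\cA_F$-module $X$, composition with $\tau$ gives
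\[
\Hom_{\cA_F}\big(X,\Hom_{\cA_F}(D_0,-)\big)\simeq\Hom_S(X(D_1),S).
\]
\end{lem}
\begin{proof}
The map $\tau$ is the coefficient of $1\in\sW_F$, multiplied by $\rho(D_1,D_0)/\phi(D_1,D_0)$. So it is $S$-linear on both sides. It suffices to show that $\tau$ pairs $\Hom_{\cA_F}(D,D_1)$ perfectly with $\Hom_{\cA_F}(D_0,D)$, for all $D\in\St(F)$.

Every chamber of $\St(F)$ lies on a minimal gallery from $D_0$ to $D_1$. So by \eqref{eq:tri}, the value $\tau\big(r(D_1,uD)u\cdot r(D,wD_0)w\big)$ is $1$ if $w=u^{-1}$. It is $0$ if $w\neq u^{-1}$ and $\ell(D,wD_0)\le\ell(D,u^{-1}D_0)$. The matrix of the pairing is therefore unitriangular.
\end{proof}

\begin{prop}\label{prop:CM}
The algebra $A$ is a maximal Cohen--Macaulay $R$-module, and $A=\End_R(M)$.
\end{prop}
\begin{proof}
Let $\fn\subset S^\sW$ be the augmentation ideal, and let bars denote reduction modulo $\fn$. Fix $C$ and put $P=\Hom(C,-)$. We show that $\Ext^i_{\bar A}(X,\bar P)=0$ for $i<n$ and every finite-dimensional $\bar A$-module $X$. Then the local cohomology of $\bar A$ at the vertex vanishes below degree $n$. Since $A$ is free over $S^\sW$, it has depth $2n$. The second claim then follows from Proposition~\ref{prop:order}, since both sides are reflexive.

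The space $P(D)$ has the $S$-basis $w\,r(D',C)$, where $wD'=D$. Give this element the size $|D'|$. By \eqref{eq:tri}, the resulting filtration and its graded pieces do not depend on the galleries. Choosing galleries through the gates, we decompose the restriction of $P$ to $\cA_F$ as $\bigoplus_{F'\in\hW F}P^{F'}$. Here $P^{F'}$ is a representable module, spanned by the basis elements with $wF'=F$.

Let $F'^-\in\St(F')$ be the chamber opposite to $F'\circ C$. It is the unique chamber of largest size in $\St(F')$. By Lemma~\ref{lem:frob}, a homomorphism $X\to\bar P^{F'}$ is determined by its coefficient at $F'^-$, and this is an arbitrary element of $\Hom_S(X(F'^-),\bar S)$. Since $\bar S$ is self-injective, $\bar P$ is injective over $\bar\cA_F$. So the complex $\Hom(K_\bullet(X),\bar P)$ computes $\Ext_{\bar A}(X,\bar P)$.

Filter this complex by the size of the values of a homomorphism. The differential is given by restriction, so it preserves the filtration. The associated graded complex is the sum over $D$ of $\Hom_S(X(D),\bar S)$ tensored with the cellular cochains on the faces $F'$ with $F'^-=D$.

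These are the faces of $\ol D$ which lie in no facet invisible from a point of $C$. For $D\neq C$, the union of the invisible facets is contractible, so we get an acyclic complex. For $D=C$ it is the whole boundary, so the cohomology lies in degree $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, {\rm(c)}$\Rightarrow${\rm(a)}$\Rightarrow${\rm(b)}]
Assume (c). By Lemmas~\ref{lem:unfold} and~\ref{lem:KLRW}, every $\cA_F$ has finite global dimension. By Proposition~\ref{prop:cell}, so does $A$. By Proposition~\ref{prop:CM}, $A$ is an NCCR.

NCCRs are preserved by adjoining variables and by completion at a closed point. The slice $Y$ meets every $\Gr^\nu$ with $\mu\le\nu\le\la$. So (a) implies (b).
\end{proof}

\subsection{Gluing}
We say that a derivation of an algebra \emph{lifts} to a module $P$ if some operator on $P$ satisfies the Leibniz rule with respect to it. The obstruction lies in $\Ext^1(P,P)$. The next lemma is standard.

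\begin{lem}\label{lem:depth}
Let $A'$ be a finite algebra over a normal Cohen--Macaulay domain. Let $P$ be a finite $A'$-module which is reflexive over that domain, with $\End_{A'}(P)$ maximal Cohen--Macaulay. Then $\Ext^1_{A'}(P,P)$ has no associated prime of height at least $3$.
\end{lem}
\begin{proof}
A surjection $Q\to P$ from a finite free module, with kernel $\Omega$, gives an exact sequence
\[
0\to\End(P)\to\Hom(Q,P)\to\Hom(\Omega,P)\to\Ext^1(P,P)\to0 .
\]
Localize at a prime $\fp$ of height at least $3$. The two middle terms have depth at least $2$. So $H^0_\fp(\Ext^1(P,P))$ embeds into $H^2_\fp(\End(P))=0$.
\end{proof}

\begin{lem}\label{lem:lift}
Every vector field on $Y$ lifts to $M$, and hence to a derivation of $A$.
\end{lem}
\begin{proof}
By Lemma~\ref{lem:depth}, it suffices to check this in codimension two. On the smooth locus $M$ is locally free. At a general point of a leaf of codimension two, $Y$ is analytically the product of a Kleinian singularity and a disc. There $M$ is the sheaf of invariants in $\cO\otimes V$ on the smooth cover, for a representation $V$ of the covering group. Vector fields lift to the cover, and so they act on $M$.
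\end{proof}

Let $\la$ be a sum of admissible coweights, and let $\Gr^\mu$ be the closed orbit in $\ol\Gr^\la$. Pull $M$ back to the open subset $\mathcal V=\mathbb A^k\times Y$ of $\ol\Gr^\la$. The translates of $\mathcal V$ cover $\ol\Gr^\la$, because their union is invariant and contains the closed orbit.

\begin{prop}\label{prop:glue}
For $g,g'\in G(\cO)\rtimes\mathbb G_m$, the sheaves $g_*M$ and $g'_*M$ are locally isomorphic on $g\mathcal V\cap g'\mathcal V$. Thus the bimodules $\mathcal Hom(g_*M,g'_*M)$ are Morita equivalences, and they glue the module categories of the NCCRs $\mathcal End(g_*M)$ to a stack on $\ol\Gr^\la$.
\end{prop}
\begin{proof}
The group acts through a connected algebraic quotient. For a point $x$, the set of $g$ with $x\in g\mathcal V$ is open in this quotient, hence connected. By Lemma~\ref{lem:lift}, the local flows of the action lift to $M$. So the isomorphism class of the analytic stalk of $g_*M$ at $x$ is locally constant in $g$, hence constant. Finite modules over a local ring with isomorphic completions are isomorphic. The cocycle condition is given by composition.
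\end{proof}

\section{Non-existence}\label{sec:non}

Suppose that (c) fails. Among the pairs violating it, choose $(p,\ga)$ with $\ga$ of least height. This pair is minimal, so $\la-\bar\ga$ is dominant by Lemma~\ref{lem:zigzag}. We replace $\mu$ by $\la-\bar\ga$. Then $n$ is the height of $\ga$. We must show that $\widehat R[[z_1,\dots,z_k]]$ has no NCCR for any $k\geq0$, where $\widehat R$ is the completion at the vertex.

Call a face $F$ \emph{singular} if $\cA_F$ is given by a single factor $H^{p'}_{\ga'}$ with $(p',\ga')$ singular. Such a pair is minimal. Its support is connected and contains $p'$, so $F$ is a vertex. Let $T_F$ be the corresponding cyclotomic algebra. Singular vertices exist, because we can place all the coordinates in the class of one $s_k$, with the labels prescribed by a $\sigma$-translate of $\ga$. For all other faces, $\cA_F$ has finite global dimension, by the choice of $\ga$ and Lemma~\ref{lem:KLRW}.

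\subsection{The quantization}

\begin{lem}\label{lem:simple}
The ring $A_1$ is simple.
\end{lem}
\begin{proof}
Let $I\neq0$ be an ideal. The group $\hW$ acts faithfully on $S=\bC[y]$. So multiplying an element of $I$ on both sides by polynomials, and subtracting, we can reduce its support to one element. Hence $I\cap S\subset\End(C)$ is nonzero for every $C$. Let $V_C\subsetneq\bC^n$ be its zero set. We have $V_{C+\xi}=V_C+\xi$. Using the morphisms $\phi(C,C')$ and $\phi(C',C)$, we see that $V_C$ and $V_{C'}$ agree off the complexified matter walls separating $C$ and $C'$.

Suppose $z\in V_C$. The matter walls whose complexifications contain $z$ all pass through $\operatorname{Re}z$. So the component of their complement which contains $C$ is an open cone. If $C+\xi$ lies in this cone, then $z-\xi\in V_C$. Such $\xi$ are Zariski dense, which is a contradiction. So every $V_C$ is empty, and $I=A_1$.
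\end{proof}

\begin{lem}\label{lem:sing}
There is a fully faithful triangulated functor
\[
\Dsg(A_1)\to\prod_F\underline{\mathrm{Mod}}\,T_F ,
\]
where $F$ runs over the singular vertices modulo $\hW$ and the factors are the stable module categories. The ring $A_1$ has infinite global dimension.
\end{lem}
\begin{proof}
Induction and restriction descend to adjoint functors on $\Dsg$. By Proposition~\ref{prop:cell}, the counit $\bigoplus_F\Ind_FX\to X$, summed over the singular vertices modulo $\hW$, is an isomorphism in $\Dsg(A_1)$. So restriction to these vertices is fully faithful. Now apply Lemma~\ref{lem:KLRW}. Since $T_F$ is self-injective, $\Dsg(T_F)=\underline{\mathrm{Mod}}\,T_F$.

Let $F=\{x\}$ be a singular vertex and $L$ a simple $T_F$-module. It has infinite projective dimension over $\cA_F$, by Lemmas~\ref{lem:KLRW} and~\ref{lem:zigzag}. The ring $S$ acts on $L$ with the single generalized eigenvalue $x$. By \eqref{eq:tri} and \eqref{eq:gate}, the coset $u\sW_F$ contributes the eigenvalue $ux$ to $\Ind_FL$. So the central subalgebra $S^{\sW_F}$ of $\cA_F$ splits off $L$ from the restriction of $\Ind_FL$. Hence $\Ind_FL$ has infinite projective dimension.
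\end{proof}

\subsection{Deforming an arbitrary resolution}
From now on, suppose that $\End(M')$ is an NCCR of $R'=\widehat R[[z_1,\dots,z_k]]$.

\begin{lem}\label{lem:P}
There is a nonzero finite graded $A$-module $P$, reflexive over $R$, such that $B=\End_A(P)$ is maximal Cohen--Macaulay and has finite global dimension. The module $P$ is projective off a closed cone $\Sigma\subset Y$ of codimension at least $4$.
\end{lem}
\begin{proof}
Let $f\in\fn$ be homogeneous. It is nilpotent in each $T_F$. So by Lemma~\ref{lem:KLRW} and Proposition~\ref{prop:cell}, the ring $A[f^{-1}]$ has finite global dimension. The ideal $\fn R$ has height $n\ge5$. So $A_\fp$ has finite global dimension for all primes $\fp$ of height at most $2$.

The same holds for $A'=A\otimes_RR'$, since $R\to R'$ is a regular homomorphism in characteristic zero. Indeed, a simple $A'_\fq$-module is a summand of $L\otimes_{k(\fp)}k(\fq)$, with $\fp=\fq\cap R$ and $L$ simple over $A_\fp$, and $k(\fq)$ has a finite free resolution over the fiber ring. Over an NCCR, maximal Cohen--Macaulay modules are projective \cite[\S2]{IW}. So reflexive $A'$-modules are projective in codimension two.

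Put $P'=\Hom_{R'}(M',M\otimes_RR')$. Then $\End_{A'}(P')=\End(M')^{\mathrm{op}}$, since both sides are reflexive and they agree in codimension one. By Lemma~\ref{lem:depth}, $\Ext^1_{A'}(P',P')=0$. So derivations of $A'$ lift to $P'$.

Lift $\partial/\partial z_k$ to an operator $\nabla$. Taylor's formula gives $P'=(\ker\nabla)[[z_k]]$. In this way we remove the variables $z_j$ one at a time, keeping all the properties. Next lift the grading derivation of $A$. As in \cite[Proposition~6.1]{KMV}, the generalized eigenspaces of the lift span a finite graded $A$-module $P$ with completion $P'$. After shifting summands, its degrees are integers. The properties of $B$, and the vanishing of $\Ext^1_A(P,P)$, can be checked after completion.

The non-projective locus $\Sigma$ is the support of the cokernel of the map $\Hom_A(P,A)\otimes_AP\to\End_A(P)$. By Lemma~\ref{lem:lift} and the vanishing of $\Ext^1_A(P,P)$, every vector field on $Y$ lifts to this cokernel. So $\Sigma$ is a union of symplectic leaves, and its codimension is even. The codimension is greater than two, hence at least four.
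\end{proof}

The algebra $A_1$ has a filtration, bounded below, with $\gr A_1=A$. So it is noetherian, of Gelfand--Kirillov dimension $2n$.

\begin{lem}\label{lem:deform}
There is a finite $A_1$-module $P_1$ with the following properties.
\begin{enumerate}
\item[(i)] The algebra $B_1=\End_{A_1}(P_1)$ has a filtration, bounded below, with $\gr B_1=B$.
\item[(ii)] We have $\Ext^i_{A_1}(P_1,A_1)=0$ for $i>0$.
\item[(iii)] The module $P_1$ is a generator. Hence it is finite and projective over $B_1$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $U=Y\setminus\Sigma$. The algebras $A$ and $B$ are Cohen--Macaulay, so $H^1$ and $H^2$ of both vanish on $U$. The global sections of $A$, $B$ and $P$ on $U$ are these modules themselves. The module $P$ is Cohen--Macaulay on $U$. So by Grothendieck's finiteness theorem, $H^1(U,P)$ is a finite $R$-module. It is supported on $\Sigma$.

Ore localization at homogeneous elements of $R$ makes $A_\hbar/\hbar^l$ into a sheaf of graded algebras on $U$. The obstructions to lifting the locally projective module $P|_U$ lie in $H^2(U,B)=0$. So we obtain compatible graded locally projective lifts $\cP_l$. Let $P_\hbar$ and $B_\hbar$ be the degreewise inverse limits of $\Gamma(U,\cP_l)$ and $\Gamma(U,\mathcal End\,\cP_l)$. They have no $\hbar$-torsion and are bounded below. We have $B_\hbar/\hbar=B$, because $H^1(U,B)=0$. The quotient $P_0=P_\hbar/\hbar$ is a submodule of $P$ over both $A$ and $B$.

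In degree $j$, the codimension of $P_0$ in $P$ is at most
\[
\sum_{l\ge1}\dim H^1(U,P)_{j-2l}=O(j^{2n-4}).
\]
Since $P$ has dimension $2n$, it follows that $P_0$ has full rank. So $\End_A(P_0)$ is an order containing $B$. The order $B$ is maximal, since it is reflexive and is a matrix algebra in codimension one. Hence $\End_A(P_0)=B$.

Put $P_1=P_\hbar/(\hbar-1)$. Then $\gr P_1=P_0$, and $\gr\End_{A_1}(P_1)$ embeds into $\End_A(P_0)=B$. So $\End_{A_1}(P_1)=B_\hbar/(\hbar-1)$. This proves (i).

For $i>0$, let $N=\Ext^i_{A_\hbar}(P_\hbar,A_\hbar)$. The quotient $N/\hbar N$ embeds into $\Ext_A^i(P_0,A)$. This is a finite torsion $R$-module, on which the actions of $R$ through $A$ and through $B$ agree. By the graded Nakayama lemma, $N$ is finite over $B_\hbar$. So $N_1=N/(\hbar-1)N=\Ext^i_{A_1}(P_1,A_1)$ is finite over $B_1$. Its Gelfand--Kirillov dimension over $A_1$ is less than $2n$.

A finite set of $B_1$-generators embeds $A_1/\operatorname{Ann}N_1$ into a finite sum of copies of $N_1$. So the annihilator is nonzero, and $N_1=0$ by Lemma~\ref{lem:simple}. This proves (ii).

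The module $P_1$ has Gelfand--Kirillov dimension $2n$, so it is not a torsion module over the simple noetherian ring $A_1$. Hence $\Hom(P_1,A_1)\ne0$. The trace ideal of $P_1$ is then all of $A_1$. Morita theory gives (iii).
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, {\rm(b)}$\Rightarrow${\rm(c)}]
Let $(X_F)$ be the image of $P_1$ under the functor of Lemma~\ref{lem:sing}. By property (ii), morphisms $P_1\to P_1[i]$ in $\Dsg(A_1)$ are the stable endomorphisms for $i=0$, and the ordinary $\Ext^i$ for $i>0$ (see \cite[Proposition~1.21]{Orl}). Hence
\begin{equation}\label{eq:ext}
\Ext^i_{A_1}(P_1,P_1)=\bigoplus_F\Ext^i_{T_F}(X_F,X_F),\qquad i>0 .
\end{equation}
Also, the stable endomorphism ring of each $X_F$ has at most countable dimension.

Since $T_F$ has finite representation type, $X_F$ is a direct sum of finite-dimensional indecomposable modules \cite{RT}. Only finitely many of them are non-projective. Otherwise the stable endomorphism ring would contain $\bC^{\mathbb N}$, which has uncountable dimension. So the spaces \eqref{eq:ext} are finite-dimensional.

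We claim that they vanish for $0<i<2n-1$. Let $i>0$ be least with $E=\Ext^i_{A_1}(P_1,P_1)\ne0$, if there is one. A resolution $Q_\bullet\to P_1$ by finite free modules gives an exact sequence of $B_1$-modules
\[
0\to B_1\to\Hom(Q_0,P_1)\to\dots\to\Hom(Q_i,P_1)\to N\to0,
\]
with $E\subset N$. By (iii), this is a projective resolution of $N$ of length $i+1$. The module $E$ is finite-dimensional, and $\gr B_1$ is Cohen--Macaulay of dimension $2n$. So $\Ext^j_{B_1}(E,B_1)=0$ for $j<2n$. If $i+1<2n$, dimension shifting gives $\Hom(E,N)=0$, which is false. This proves the claim.

By \eqref{eq:ext} and Lemma~\ref{lem:zigzag}, every $X_F$ is projective. So $P_1$ is zero in $\Dsg(A_1)$, and it has finite projective dimension. By (ii) it is projective. By (iii), $A_1$ is then Morita equivalent to $B_1$. But $B_1$ has finite global dimension, because $\gr B_1=B$ does. This contradicts Lemma~\ref{lem:sing}.
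\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:table} and~\ref{cor:min}]
A singular pair $(p,\ga)$ exists if and only if $\om_p$ is not minuscule. If $\om_p$ is not minuscule and $\bar\om_p$ occurs in $\la$, a minimal singular pair gives a dominant coweight $\la-\bar\ga$, at which (b) fails. So (c) holds for the smallest dominant $\mu\le\la$ if and only if $\la$ is a sum of admissible coweights. The table lists the restrictions of the minuscule weights of $\tg$. Finally, $\theta^\vee$ is a sum of admissible coweights exactly in types A, B, C, $F_4$ and $G_2$.
\end{proof}

\end{document}
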